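\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\B{\mathbb{B}}
\def\TV{d_{\rm TV}}
\def\avg{\frac1N\sum_{i=1}^N}

\begin{document}

\begin{center}
{\Large\bf An unconditional $k^2$ barrier for sparse PCA\\[3pt] with limited memory or communication}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A $k$-sparse leading eigenvector of an $N$-dimensional spiked covariance matrix
can be estimated from about $k$ Gaussian observations, but the known efficient
methods need about $k^2$. We prove, with no complexity-theoretic hypothesis,
that this gap is unavoidable for all estimators that use nearly linear memory
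and few passes over the data, when $k\le N^{1/5}$. Up to logarithmic factors,
any estimator that does better than guessing from $n\ll k^2$ observations, with
$p$ passes and $s$ bits of memory, has $ps\ge Nk^2/n$. Its running time is not
restricted. The result follows from a nearly tight lower bound of $Nk$ bits for
fully interactive distributed protocols. Over $l_q$ balls, the minimax risk of
low-memory estimators therefore jumps from its trivial value to the
unrestricted minimax rate, at the sample size where diagonal thresholding
becomes consistent.
\end{abstract}

\section{Introduction}

Consider $n$ independent Gaussian observations in $\R^N$ with covariance
$I+\lambda\theta\theta^T$. When $N$ is much larger than $n$, the unit vector
$\theta$ can be estimated only under a structural assumption such as sparsity.
Birnbaum, Johnstone, Nadler and Paul \cite{BJNP} obtained minimax lower bounds
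for $\theta$ in an $l_q$ ball, and matching upper bounds appear in
\cite{VL,CMW}. For fixed $\lambda$ and a vector with about $k$ significant
coordinates, these results say that consistent estimation is possible once
$n\gg k\log N$.

The estimators that work at this sample size search over all supports. Those of
low complexity need much more data. Diagonal thresholding \cite{JL} is
consistent when $n\gg k^2\log N$. The two-stage scheme of \cite{BJNP} and the
iterative scheme of \cite{Ma} improve its rate, but they start from it and
inherit this requirement. Covariance thresholding \cite{DM} improves only the
logarithm. The central question left by the minimax theory is thus:
\textit{can any estimator of low complexity succeed when $k\ll n\ll k^2$?}

The evidence for a negative answer is of two kinds. Reductions
\cite{BR,WBS,GMZ,BB} exclude all polynomial-time methods, but they assume the
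planted clique conjecture. Unconditional results concern methods of a prescribed
algebraic form, such as semidefinite relaxations \cite{KNV}, sums of squares
\cite{PR} and low-degree polynomials \cite{DKWB}.

A third approach limits memory and access to the data, and allows arbitrary
computation otherwise. This fits the methods used in practice, which keep a few
vectors of length $N$ and sweep through the sample repeatedly. Lower bounds of
this type are known for sparse means \cite{BGMNW}, for a single very weakly
correlated pair of coordinates \cite{Sh,DS}, and for tensor PCA \cite{DH}. For
the sparse spiked covariance model the closest result is that of Garg, Hastings,
Pabbaraju and Sharan \cite{GHPS}. They show that, for a small constant
$\lambda$, detection with $p$ passes and $s$ bits requires
$psn\gtrsim N^{0.99}/k$. This places no restriction on an algorithm that can
store one vector of length $N$.

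In this paper we show that, up to logarithmic factors,
\[
 psn\ \gtrsim\ Nk^2\qquad\text{whenever } k\lesssim n\lesssim k^2
 \text{ and } N\gtrsim kn^2 .
\]
At $s\approx N$ and $p\approx1$ this is the conjectured threshold
$n\approx k^2$. To our knowledge it is the first unconditional proof of this
threshold for a class of algorithms defined only by its resources. It holds for
detection as well as for estimation.

We deduce it from a result on distributed data. If the sample is split among
machines, each of which has too few observations to succeed alone, they must
exchange about $Nk$ bits, however they interact. This is essentially the cost of
sending a sufficient sample to one place.

Together with a one-pass version of the scheme of \cite{BJNP}, these bounds
determine the minimax rate over $l_q$ balls under a memory constraint; see Table
\ref{T}.

\begin{table}[t]
\begin{center}
\begin{tabular}{|l|c|c|c|}
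\hline
{\bf Estimators} & $n\ll k$ & $k\ll n\ll k^2$ & $n\gg k^2$\\ \hline
unrestricted & inconsistent & $(k\log N/n)^{1-q/2}$ & $(k\log N/n)^{1-q/2}$\\ \hline
$ps=N^{1+o(1)}$ & inconsistent & {\bf no better than guessing} & $(k\log N/n)^{1-q/2}$\\ \hline
\end{tabular}
\caption{Minimax risk over an $l_q$ ball of effective sparsity $k=N^\alpha$,
$0<\alpha<1/5$, for fixed $\lambda$ and $n\le N$. Here $\ll$ means smaller by a
power of $N$. The bold entry is proved in this paper.}\label{T}
\end{center}
\end{table}

Section \ref{sec:setup} describes the model and the classes of estimators.
Section \ref{sec:lower} states the lower bounds and outlines their proof.
Section \ref{sec:upper} treats attainment, and Section \ref{sec:disc} lists what
remains open. The proofs are in the Appendix.

\section{Problem setup}\label{sec:setup}

We observe
\begin{equation}\label{eq:model}
 X_t=\sqrt\lambda\,g_t\,\theta+Z_t,\qquad t=1,\dots,n,
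\end{equation}
where $\|\theta\|=1$ and the $g_t\sim N(0,1)$ and $Z_t\sim N(0,I_N)$ are
independent. Write $P_\theta$ for the law of the sample and $Q$ for its law when
$\lambda=0$. Estimators are unit vectors. As in \cite{BJNP}, the loss is
$L(\widehat\theta,\theta)=2(1-|\langle\widehat\theta,\theta\rangle|)$. Its
largest value is $2$, which is also the limiting risk of a random guess.

Throughout, $0<\lambda\le\lambda_0$ for a fixed but arbitrary $\lambda_0$. The
letters $C,c$ denote positive constants that depend only on $\lambda_0$. We put
\[
 \Lambda=\log(k/\lambda)
\]
and assume that $\Lambda\ge2$.

\subsection{Sparsity of the eigenvector}

For $0<q<2$ and an integer $1\le k\le N$, let
\[
 \Theta_q(k)=\Big\{\theta\in\R^N:\ \|\theta\|=1,\
 \sum_i|\theta_i|^q\le k^{1-q/2}\Big\}.
\]
This is the parameter space of \cite{BJNP}, with the radius written so that $k$
is an effective sparsity. For the lower bounds we use the prior $\pi_k$, under
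which $\theta=k^{-1/2}\mathbf 1_S$ and $S$ is a uniformly chosen set of $k$
coordinates. It is supported on $\Theta_q(k)$ for every $q$. Let
$P=\int P_\theta\,\pi_k(d\theta)$.

\subsection{Estimators with limited memory or communication}

A \textit{$(p,s)$-algorithm} has a state of $s$ bits and reads
$X_1,\dots,X_n$, in this order, $p$ times. After each observation the new state
is an arbitrary measurable function of the old state, the observation, the time
and a random seed. The output is a function of the final state and the seed.
Observations are read exactly, and there is no charge for the seed or for the
time and space used within an update.

A \textit{$B$-bit protocol} involves $m$ machines that hold disjoint parts of
the sample and share a random seed. They write $B$ bits on a public board, one
at a time. The board and the seed determine who writes next, and the new bit is
an arbitrary measurable function of the board, the seed and the writer's data.
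The \textit{transcript} is the final board together with the seed.

\section{Lower bounds on the risk}\label{sec:lower}

\begin{theorem}\label{th:memory}
Suppose that
\[
 \frac k\lambda\le n\le\frac{k^2}{\lambda^2\Lambda^{11}},\qquad
 N\ge\lambda kn^2\Lambda^{17},\qquad
 ps\le\frac{Nk^2}{\lambda^3\,n\,\Lambda^{11}} .
\]
Then every estimator computed by a $(p,s)$-algorithm satisfies
\begin{equation}\label{eq:overlap}
 \int\E_\theta\langle\widehat\theta,\theta\rangle^2\,\pi_k(d\theta)\le C/\Lambda .
\end{equation}
In particular, its maximal risk over $\Theta_q(k)$ is at least
$2-C\Lambda^{-1/2}$. Moreover, for every test of $Q$ against $P$ computed by such
an algorithm, the two error probabilities sum to at least $1-C/\Lambda$.
\end{theorem}

Thus, for fixed $\lambda$, an iterative method that stores a bounded number of
$N$-vectors to logarithmic precision needs about $k^2/n$ passes, whatever its
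update rule. For weak spikes the bound is stronger by the factor $1/\lambda$,
relative to the threshold $k^2/\lambda^2$. If $\lambda$ is a small negative power
of $N$, then $ps$ must be polynomially larger than $N$ even within a logarithmic
factor of that threshold.

Theorem \ref{th:memory} is a consequence of the next result.

\begin{theorem}\label{th:comm}
Let each of $m$ machines hold at most $b=\lfloor k/(\lambda\Lambda^6)\rfloor$
observations, and suppose that
\begin{equation}\label{eq:hyp}
 m\le\frac{k}{\lambda\Lambda^4},\qquad
 N\ge\frac{k^3m^2\Lambda^4}{\lambda},\qquad
 B\le\frac{Nk}{\lambda^2\Lambda^4}.
\end{equation}
For every $B$-bit protocol, the laws of the transcript under $P$ and $Q$ are
within $C/\Lambda$ in total variation. Every estimator based on the transcript
satisfies \eqref{eq:overlap}.
\end{theorem}

\begin{remark}
Exhaustive search estimates a $k$-sparse $\theta$ to any fixed accuracy from
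$O(k\log N/\lambda^2)$ observations \cite{VL}. After rounding, these occupy
$O(Nk\log^2N/\lambda^2)$ bits. So the bound on $B$ is sharp up to logarithmic
factors whenever that many observations are available. For the same reason, with
$\lambda$ fixed, the bound on $ps$ is sharp up to logarithmic factors at
$n\asymp k\log N$.
\end{remark}

\subsection*{Idea of the proof}

A common route to communication bounds is to show that the transcript under a
\textit{fixed} parameter is close to the transcript under $Q$. That is false
here, since a few observations written on the board already reveal extra
variance in a known direction $\theta$. We must use the average over $\theta$.

The data sets that produce a given transcript form a product set $R$, with one
factor per machine. As in the corruption method \cite{Raz}, we prove a one-sided
bound, $P(R)\ge(1-o(1))Q(R)$, for most such sets. We do so by planting the
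support inside $R$ one coordinate at a time, while following the conditional law
of the factor scores $g=(g_t)$.

Take $\lambda=1$. An average column of the data matrix receives $B/N$ bits of
the transcript. If it is planted, a fraction of order $1/k$ of this information
concerns $g$. The $k$ planted columns therefore reveal about $B/N$ bits about
$g$ in total. On the other hand, about $k$ bits about $g$ are needed before one
more planted column can be told from noise, unless its sample variance gives it
away, which requires $n\gtrsim k^2$. So the planting can be completed when
$B\ll Nk$ and $n\ll k^2$.

This reasoning treats the columns as independent given $R$. To justify that, we
first cut $R$ into pieces on which the column marginals are stable under
exponentially large changes of measure (Lemma \ref{lem:pure}). The greedy form
of this lemma follows the density-restoring partitions of \cite{GPW}. Its
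conclusion is in the spirit of the decompositions into near-product measures in
\cite{El,Au}.

\section{Attainment of the minimax rate in one pass}\label{sec:upper}

Above the threshold, the memory constraint costs nothing. The estimator below is
the two-stage coordinate selection of \cite{BJNP}, simplified by sample
splitting. We include it to complete the picture.

Let $\mathbf S^{(1)},\mathbf S^{(2)},\mathbf S^{(3)}$ be the sample covariance
matrices of three consecutive thirds of the data. Put
$\tau=A\sqrt{\log N/n}$, where $A=A(\lambda_0)$ is a large constant.
\begin{enumerate}
\item Select $J=\{i:\mathbf S^{(1)}_{ii}>1+2\tau\}$.
\item Let $u$ be the leading eigenvector of $\mathbf S^{(2)}_{JJ}$, padded with
zeros.
\item Set to zero the entries of $(\mathbf S^{(3)}-I)u$ of modulus at most
$2\tau$, and normalize.
\end{enumerate}
If $|J|>\sqrt n$, or if a step is undefined, return a fixed unit vector.

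\begin{proposition}\label{prop}
Fix $\lambda$ and $q$. Suppose that $n\le N$ and $k^2\log N/n\to0$. This
estimator can be computed with $p=1$ and $s=O(N\log N)$, and its maximal risk
over $\Theta_q(k)$ is $O((k\log N/n)^{1-q/2})$.
\end{proposition}

Let $R^*(p,s)$ be the minimax risk over $\Theta_q(k)$ among $(p,s)$-algorithms.

\begin{corollary}\label{cor}
Fix $\lambda>0$, $0<q<2$, $0<\alpha<1/5$ and $1<\beta\le1/\alpha$. Let
$k=\lfloor N^\alpha\rfloor$, $n=\lfloor k^\beta\rfloor$ and $N\to\infty$.
\begin{itemize}
\item[(a)] If $\beta<2$ and $ps\le N^{1+\alpha(2-\beta)-\delta}$ for some
$\delta>0$, then $R^*(p,s)\to2$.
\item[(b)] If $\beta>2$, then $R^*(1,s)\asymp(k\log N/n)^{1-q/2}$ for some
$s=O(N\log N)$.
\end{itemize}
\end{corollary}

Part (a) follows from Theorem \ref{th:memory}, because $\alpha(1+2\beta)<1$.
Part (b) combines Proposition \ref{prop} with the ultra-sparse lower bound of
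\cite{BJNP}. In both cases the unrestricted minimax risk is of order
$(k\log N/n)^{1-q/2}$ \cite{BJNP,CMW}, which tends to zero as a power of $N$.

\section{Summary and Discussion}\label{sec:disc}

For $k\le N^{1/5}$, the sample size that diagonal thresholding needs is
necessary, up to logarithmic factors, for every estimator with nearly linear
memory and few passes. Refinements of diagonal thresholding can improve its
rate, but within these resources they cannot materially enlarge the region of
consistency.

Three limitations should be noted. First, we expect the threshold $k^2$ for all
$k\le\sqrt N$, but the proof needs $N\gtrsim kn^2$. For $k>N^{1/5}$, Theorem
\ref{th:memory} applied with a smaller sparsity shows only that about $N^{2/5}$
observations are needed. This is still a polynomial gap for $k\ll N^{2/5}$.
Second, for $k\ll n\ll k^2$ the least possible value of $ps$ lies between
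$Nk^2/n$ and $Nk$, up to logarithms, and we do not know where. Third, the
results say nothing about polynomial-time algorithms that store the whole
sample.

\appendix
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\renewcommand{\thelemma}{A.\arabic{lemma}}

\section{Proofs}

We write $D(\cdot\|\cdot)$ for Kullback--Leibler divergence and $\nu f$ for
$\int f\,d\nu$. Besides Pinsker's inequality $\TV^2\le D/2$, we use three
standard facts.
\begin{itemize}
\item[(F1)] The divergence of a law from a product measure is at least the sum of
the divergences of its marginals.
\item[(F2)] Any law $\rho$ on $\R^d$ can be coupled with the standard Gaussian
law $\gamma_d$ so that the mean squared distance is at most $2D(\rho\|\gamma_d)$
\cite{Ta}.
\item[(F3)] For i.i.d.\ $x_i$ and independent signs $\sigma_i$, let
$\mathcal R(\mathcal F)=\E\sup_{f\in\mathcal F}N^{-1}\sum_i\sigma_if(x_i)$. Then
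$\E\sup_f\pm(N^{-1}\sum_if(x_i)-\E f)\le2\mathcal R(\mathcal F)$. The quantity
$\mathcal R$ is unchanged by taking mixtures or negatives and is subadditive
under sums of classes. Composition with an $a$-Lipschitz function multiplies it
by at most $a$ \cite{LT}.
\end{itemize}

Sections \ref{A1}--\ref{A5} prove Theorem \ref{th:comm}. The four lemmas are
proved in Section \ref{sec:lemmas}.

\subsection{The likelihood ratio of one column}\label{A1}

We may assume that $\Lambda$ exceeds a large constant, since otherwise the
claims are trivial. We may also fix the seed and give every machine exactly $b$
observations. Put
\[
 \mu^2=\lambda/k=e^{-\Lambda},\qquad \zeta=e^{-10\Lambda},\qquad
 \varepsilon=\frac1{k\Lambda^2}.
\]
Then $k,m,b\le Ce^\Lambda$ and $b\ge\Lambda^2$. By \eqref{eq:hyp},
\begin{equation}\label{eq:sizes}
 \mu^2b\le\Lambda^{-6},\quad \mu^2m\le\Lambda^{-4},\quad
 m\sqrt{b/N}\le\varepsilon\Lambda^{-3},\quad m\sqrt{k/N}\le C\varepsilon,\quad
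 m\zeta\le\varepsilon\Lambda^{-2}.
\end{equation}

Let $x_{ij}\in\R^b$ list the $i$th coordinates of the observations of machine
$j$. We call $x_i=(x_{i1},\dots,x_{im})$ the $i$th \textit{column}. Let $\gamma$
be the standard Gaussian law on $\R^b$, and let $\gamma^\circ$ be $\gamma$
conditioned on the ball $\B=\{g:\|g\|^2\le2b\}$. Note that
$\gamma(\B)\ge1-e^{-b/8}$.

Given the factor scores $g\in\R^b$ of machine $j$, the $x_{ij}$ are independent.
For $i\notin S$ they have law $\gamma$. For $i\in S$ they have density
\[
 \ell_g(x)=\exp\big(\mu\langle g,x\rangle-\mu^2\|g\|^2/2\big)
\]
with respect to $\gamma$. Let $h_g(x)$ be the point of
$[1-\Lambda^{-2},1+\Lambda^{-2}]$ nearest to $\ell_g(x)$. For a law $\rho$ on
$\B$ put $h_\rho=\int h_g\,\rho(dg)$, and let $\mathcal H$ be the class of all
such mixtures. The norm $\|\cdot\|_\gamma$ is that of $L^2(\gamma)$.

\begin{lemma}\label{lem:h}
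Let $g,g'\in\B$, let $\rho$ be a law on $\B$, and let $\nu$ be a law on $\R^b$.
\begin{itemize}
\item[(a)] $\|h_g-\ell_g\|_\gamma\le\zeta$ and
$\|h_g-h_{g'}\|_\gamma\le C\mu\|g-g'\|$.
\item[(b)] The laws $\rho$ and $\gamma^\circ$ can be coupled with mean squared
distance at most $4D(\rho\|\gamma^\circ)+\zeta$. Also
$\|h_\rho-1\|_\gamma^2\le C(\mu^2D(\rho\|\gamma^\circ)+\mu^4b+\zeta)$.
\item[(c)] $\int(\nu h_g-1)^2\,\gamma^\circ(dg)\le C\mu^2D(\nu\|\gamma)+\zeta$.
\end{itemize}
\end{lemma}

\subsection{Regular rectangles}

\begin{lemma}\label{lem:pure}
Let $Q_0=\gamma^{\otimes N}$, let $Q_0(A)>0$ and let $0<\delta<1$. There are
finitely many disjoint subsets $E$ of $A$, covering all of $A$ except measure at
most $\delta Q_0(A)$, with the following properties. Each has
$Q_0(E)\ge(\delta Q_0(A))^2/e$. If $\nu=Q_0(\cdot|E)$ and $\nu'$ is any
probability measure with $\nu'\le e^t\nu$, then their marginals satisfy
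\[
 \sum_{i=1}^N\TV(\nu'_i,\nu_i)^2\le2t+6 .
\]
\end{lemma}

For $F=(F_1,\dots,F_m)\in\mathcal H^m$, define two functions of
$y=(y_1,\dots,y_m)\in(\R^b)^m$:
\[
 Y_F=\sum_j\log F_j(y_j),\qquad V_F=\sum_j\big(\log F_j(y_j)\big)^2 .
\]
Let $\mathcal U$ consist of the functions $e^{\min(Y_F,6)}$, $(Y_F-1)_+$ and
$(V_F-\Lambda^{-2})_+$, for all $F$. Let $\mathcal V$ consist of the functions
$(h_g-h_{g'})^2$ and $(h_g-\ell_g)_+$, for all $g,g'\in\B$. Put
\[
 \Delta_0=\sup_{f\in\mathcal U}\Big|\avg f(x_i)-\gamma^{\otimes m}f\Big|,\qquad
 \Delta_j=\sup_{f\in\mathcal V}\Big|\avg f(x_{ij})-\gamma f\Big|\quad(1\le j\le m).
\]

\begin{lemma}\label{lem:lln}
$\sum_{j=0}^m\E_Q\Delta_j\le Cm\sqrt{b/N}$.
\end{lemma}

Each transcript corresponds to a rectangle $A_1\times\dots\times A_m$ of data
sets, and these at most $2^B$ rectangles partition the sample space. We refine
this partition in three steps.

First discard the rectangles of $Q$-measure less than $2^{-B}/\Lambda$. Next,
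apply Lemma \ref{lem:pure} with $\delta=1/(m\Lambda)$ to each factor of each
remaining rectangle. This gives smaller rectangles $R=E_1\times\dots\times E_m$,
of total $Q$-measure at least $1-2/\Lambda$. Finally, write
$\bar\Delta_j=\E_Q[\Delta_j|R]$ and call $R$ \textit{regular} if
\begin{equation}\label{eq:regular}
 \sum_{j=0}^m\bar\Delta_j\le\varepsilon\Lambda^{-2}.
\end{equation}
By Lemma \ref{lem:lln}, \eqref{eq:sizes} and Markov's inequality, the regular
rectangles have total $Q$-measure at least $1-C/\Lambda$. They are disjoint, and
the transcript is constant on each.

Until Section \ref{A5}, fix a regular $R$. Let $\nu_j=Q_0(\cdot|E_j)$, and let
$\nu_{ij}$ be the law of $x_{ij}$ under $\nu_j$. Under $Q(\cdot|R)$, column $i$
has the product law $\nu^{(i)}=\bigotimes_j\nu_{ij}$. By construction,
$\log(1/Q(R))\le2B+Cm\Lambda\le2B+N$. Hence (F1) gives
\begin{equation}\label{eq:budget}
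 \sum_jc_j\le\frac{2B}N+1,\qquad\text{where } c_j=\avg D(\nu_{ij}\|\gamma).
\end{equation}

Call $F\in\mathcal H^m$ \textit{small} if
$\sum_j\|F_j-1\|_\gamma^2\le\Lambda^{-5/2}$. Write
$\psi_i(F)=\prod_j\nu_{ij}F_j$.

\begin{lemma}\label{lem:norm}
For every small $F$ there is a set $G(F)$ of at least $(1-C\varepsilon)N$
indices such that $\psi_i(F)\le C$ for $i\in G(F)$, and
\[
 \Big|\frac1N\sum_{i\in G(F)}\psi_i(F)-1\Big|\le C\varepsilon .
\]
\end{lemma}

\subsection{Planting the support one coordinate at a time}

Let $\phi_{ij}(g)=\nu_{ij}h_g$, a number within $\Lambda^{-2}$ of $1$. For a
sequence $I$ of distinct indices define
\[
 w_j(I)=\int\prod_{i\in I}\phi_{ij}(g)\,\gamma^\circ(dg),\qquad
 \rho_j^I(dg)=\frac1{w_j(I)}\prod_{i\in I}\phi_{ij}(g)\,\gamma^\circ(dg).
\]
Put $w(I)=\prod_jw_j(I)$, $K_j(I)=D(\rho^I_j\|\gamma^\circ)$ and
$K(I)=\sum_jK_j(I)$. Apart from the truncations, $w(I)$ would be the likelihood
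ratio of $R$, and $\rho_j^I$ the posterior law of the scores, if the columns were
independent given $R$.

Let $K_0=\mu^{-2}\Lambda^{-3}$, and suppose that $|I|<k$ and $K(I)\le K_0$. Put
$F=(h_{\rho^I_j})_{j\le m}$. By Lemma \ref{lem:h}(b) and \eqref{eq:sizes},
$\sum_j\|F_j-1\|_\gamma^2\le C\Lambda^{-3}$, so $F$ is small. Write $Ii$ for $I$
followed by $i$, and $\psi_{ij}=\nu_{ij}F_j=\rho_j^I\phi_{ij}$. Then
\[
 \frac{w(Ii)}{w(I)}=\psi_i(F),\qquad
 \frac{d\rho_j^{Ii}}{d\rho_j^I}(g)=\frac{\phi_{ij}(g)}{\psi_{ij}}\in[1/2,2].
\]
Let $(p_i)$ be the probability vector supported on $G(F)\setminus I$ and
proportional there to $\psi_i(F)$. We claim that, for all $i$, $j$ and
$g\in\B$,
\begin{equation}\label{eq:step}
 p_i\le\frac CN,\qquad \psi_i(F)\ge(1-C\varepsilon)Np_i,\qquad
 \Big|\sum_ip_i\frac{\phi_{ij}(g)}{\psi_{ij}}-1\Big|\le C\varepsilon .
\end{equation}
The first two bounds follow from Lemma \ref{lem:norm} and
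$k/N\le C\varepsilon$. For the third, let $F'$ be $F$ with $F_j$ replaced by
$h_g$. Since $\|h_g-1\|_\gamma^2\le\Lambda^{-4}$, it is small too, and
$\psi_i(F')=\psi_i(F)\phi_{ij}(g)/\psi_{ij}$. This quantity is at most $C$ on
$G(F)\cup G(F')$. The sets $G(F)\setminus I$ and $G(F')$ differ in at most
$C\varepsilon N$ indices. So the claim follows from Lemma \ref{lem:norm} applied
to $F$ and $F'$.

Now generate a random sequence, starting from the empty one. If $|I|<k$ and
$K(I)\le K_0$, append an index drawn from $(p_i)$. Otherwise stop. Call the run
\textit{complete} if it reaches length $k$, and write $\mathbb P_R$ for its law.

\subsubsection*{The run is complete with high probability}

Consider one step from $I$. Splitting the logarithm of the density gives
\[
 \sum_ip_iK_j(Ii)=\sum_ip_iD(\rho_j^{Ii}\|\rho_j^I)
 +\int\Big(\sum_ip_i\frac{\phi_{ij}}{\psi_{ij}}\Big)
 \log\frac{d\rho_j^I}{d\gamma^\circ}\,d\rho_j^I .
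\]
We have $\int|\log(d\rho_j^I/d\gamma^\circ)|\,d\rho_j^I\le K_j(I)+1$. By
\eqref{eq:step}, the last term is therefore at most
$K_j(I)+C\varepsilon(K_j(I)+1)$. Since $D$ is bounded by the $\chi^2$
divergence and $p_i\le C/N$, the first term is at most $C\rho_j^IH_j$, where
\[
 H_j(g)=\avg(\phi_{ij}(g)-1)^2 .
\]
By Jensen's inequality, the definition of $\Delta_j$ and Lemma \ref{lem:h}(a),
\[
 \avg(\phi_{ij}(g)-\phi_{ij}(g'))^2\le\avg\nu_{ij}(h_g-h_{g'})^2
 \le C\mu^2\|g-g'\|^2+\bar\Delta_j .
\]
Thus $H_j(g)\le2H_j(g')+C\mu^2\|g-g'\|^2+2\bar\Delta_j$. Integrate this against
the coupling of $\rho_j^I$ and $\gamma^\circ$ in Lemma \ref{lem:h}(b), and apply
Lemma \ref{lem:h}(c) to each $\nu_{ij}$. We obtain
\[
 \rho_j^IH_j\le C\big(\mu^2c_j+\mu^2K_j(I)+\bar\Delta_j+\zeta\big).
\]
Sum over $j$, and use $\mu^2+\varepsilon\le C/k$, \eqref{eq:regular} and
\eqref{eq:budget}:
\[
 \sum_ip_iK(Ii)\le\Big(1+\frac Ck\Big)K(I)
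 +C\Big(\mu^2\Big(\frac BN+1\Big)+m\varepsilon\Big).
\]
Keep $K$ constant once the run has stopped, and iterate $k$ times from
$K(\emptyset)=0$. The expected final value of $K$ is at most
\[
 C\Big(\frac{\lambda B}N+\lambda+m\Big)\le\frac{Ck}{\lambda\Lambda^4}
 =\frac{CK_0}{\Lambda},
\]
by \eqref{eq:hyp}. An incomplete run ends with $K>K_0$. Hence
\begin{equation}\label{eq:complete}
 \mathbb P_R(\text{complete})\ge1-C/\Lambda .
\end{equation}
Also, multiplying the second bound in \eqref{eq:step} along a complete run $I$
gives
\begin{equation}\label{eq:weight}
 w(I)\ge(1-C/\Lambda)\,N^k\,\mathbb P_R(I).
\end{equation}

\subsection{Dependence between columns}

We now compare $w(I)$ with the true likelihood ratio. After a complete run
$I=(i_1,\dots,i_k)$, draw $g_j\sim\rho_j^I$ independently for $j=1,\dots,m$, and
extend $\mathbb P_R$ to these variables. Let $I_a=(i_1,\dots,i_a)$.

Put $\tilde\ell_g=\min(\ell_g,h_g)\le2$. For a sequence $J$ of at most $k$
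indices let
\[
 w_j^*(J,g)=\E_{\nu_j}\prod_{i\in J}\tilde\ell_g(x_{ij}).
\]
For $|J|<k$ define the error
\[
 e_j(J,i,g)=\Big|\frac{w_j^*(Ji,g)}{w_j^*(J,g)}-\phi_{ij}(g)\Big|\;
 \mathbf 1\{w_j^*(J,g)\ge2^{-k}\}.
\]
The ratio here is the mean of $\tilde\ell_g(x_{ij})$ under the law $\nu'$
proportional to $\prod_{i'\in J}\tilde\ell_g(x_{i'j})\,\nu_j$. When the
indicator equals one, $\nu'\le4^k\nu_j$, and
\[
 e_j(J,i,g)\le2\TV(\nu'_i,\nu_{ij})+\nu_{ij}(h_g-\ell_g)_+ .
\]
Lemma \ref{lem:pure} and Cauchy--Schwarz control the average of the first term.
The definition of $\Delta_j$ and Lemma \ref{lem:h}(a) control that of the second.
For all $J$ and all $g\in\B$, they give
\begin{equation}\label{eq:err}
 \avg e_j(J,i,g)\le C\sqrt{k/N}+\bar\Delta_j+\zeta .
\end{equation}

On the event that the run is complete, $(I_k,g_j)$ has law
$\mathbb P_R(I_k)\rho_j^{I_k}(dg)$. Sum out $i_k,\dots,i_{a+1}$ in turn. By the
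third bound in \eqref{eq:step}, each summation costs a factor of at most
$1+C\varepsilon$. So on this event the law of $(I_{a-1},i_a,g_j)$ is at most
\[
 (1+C\varepsilon)^k\,\mathbb P_R(I_a)\,\rho_j^{I_a}(dg)
 \le\frac CN\,\mathbb P_R(I_{a-1})\,\rho_j^{I_{a-1}}(dg).
\]
Let $T=\sum_{j\le m}\sum_{a\le k}e_j(I_{a-1},i_a,g_j)$. By \eqref{eq:err},
\eqref{eq:sizes} and \eqref{eq:regular},
\[
 \E_R[T;\text{ complete}]
 \le Ck\Big(m\sqrt{k/N}+\sum_j\bar\Delta_j+m\zeta\Big)\le C\Lambda^{-2}.
\]
Let $\mathcal G$ be the event that the run is complete and $T\le1/\Lambda$.
Together with \eqref{eq:complete}, this shows that
\begin{equation}\label{eq:G}
 \mathbb P_R(\mathcal G)\ge1-C/\Lambda .
\end{equation}

On $\mathcal G$, induction on $a$ shows that every indicator in $T$ equals one
and every ratio $w_j^*(I_a,g_j)/w_j^*(I_{a-1},g_j)$ is at least $1/2$. Each
ratio is then at least $\phi_{i_aj}(g_j)(1-2e_j(I_{a-1},i_a,g_j))$. Consequently
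\begin{equation}\label{eq:compare}
 \prod_jw_j^*(I,g_j)\ge(1-2/\Lambda)\prod_j\prod_{i\in I}\phi_{ij}(g_j)
 \qquad\text{on }\mathcal G .
\end{equation}

\subsection{Proof of Theorem \ref{th:comm}}\label{A5}

Let $I$ be a complete run and $\theta_I=k^{-1/2}\mathbf 1_I$. Since $R$ is a
rectangle and $\ell_g\ge\tilde\ell_g$,
\[
 \frac{P_{\theta_I}(R)}{Q(R)}
 =\prod_j\int\E_{\nu_j}\prod_{i\in I}\ell_g(x_{ij})\,\gamma(dg)
 \ge\gamma(\B)^m\int\prod_jw_j^*(I,g_j)\,\gamma^\circ(dg_j).
\]
Restrict the last integral to $\mathcal G$. By \eqref{eq:compare} and the
definition of $\rho_j^I$, the right side is at least
$(1-C/\Lambda)\,w(I)\,\mathbb P_R(\mathcal G|I)$. With \eqref{eq:weight} we
reach
\begin{equation}\label{eq:dom}
 N^{-k}P_{\theta_I}(R)\ \ge\ M(I,R):=(1-C/\Lambda)\,Q(R)\,\mathbb P_R(I,\mathcal G).
\end{equation}

Generate $\theta\sim\pi_k$ as $\theta_I$, for a uniformly chosen sequence $I$ of
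$k$ distinct indices. Each sequence has probability at least $N^{-k}$. So
\eqref{eq:dom} says that $M$ is dominated by the true joint law of $I$ and the
regular rectangle containing the data. By \eqref{eq:G}, $M$ has total mass at
least $1-C/\Lambda$. Its marginal on $R$ is dominated by both $P$ and $Q$, which
proves the bound on total variation.

An estimator $\widehat\theta$ based on the transcript is constant on each $R$.
By Cauchy--Schwarz,
$\langle\widehat\theta,\theta_I\rangle^2\le\sum_{i\in I}\widehat\theta_i^2$.
Since $p_i\le C/N$ at every step, the integral of this sum against $M$ is at most
$Ck/N$. The mass not accounted for by $M$ contributes at most $C/\Lambda$. This
proves \eqref{eq:overlap}. \hfill$\Box$

\subsection{Proof of Theorem \ref{th:memory}}

We use the standard simulation of a streaming algorithm by a protocol
\cite{AMS}. Again we may take $\Lambda$ large. Cut the sample into
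$m=\lceil n/b\rceil\le4n\lambda\Lambda^6/k$ consecutive blocks, one per machine.
In each pass the machines run the algorithm in turn, and each writes the state
on the board at the end of its block. This is a protocol with $B=mps$, and its
transcript determines the output. The hypotheses of Theorem \ref{th:memory}
imply \eqref{eq:hyp} once $\Lambda\ge16$, so Theorem \ref{th:comm} applies.
\hfill$\Box$

\subsection{Proof of Proposition \ref{prop}}

Let $\Sigma=I+\lambda\theta\theta^T$. For fixed unit vectors $u,v$ and large
$A$, Bernstein's inequality gives $|v^T(\mathbf S^{(r)}-\Sigma)u|\le\tau/2$
outside an event of probability $O(N^{-3})$. The three thirds of the sample are
independent, so the following statements hold together with probability
$1-O(N^{-2})$.

In step 1, $i\in J$ implies $\lambda\theta_i^2>\tau$, so
$|J|\le\lambda/\tau\le\sqrt n$ for large $N$. Also $i\notin J$ implies
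$\lambda\theta_i^2\le3\tau$, so
$\|\theta_{J^c}\|^2\le(3k\tau/\lambda)^{1-q/2}\to0$.

In step 2, the operator norm of $\mathbf S^{(2)}_{JJ}-\Sigma_{JJ}$ is
$O(\sqrt{(|J|+\log N)/n})=o(1)$. Hence $\langle u,\theta\rangle^2\to1$.

In step 3, each entry of $(\mathbf S^{(3)}-I)u$ is within $\tau$ of the
corresponding entry of $v=\lambda\langle u,\theta\rangle\theta$. After
thresholding, the squared distance to $v$ is at most
\[
 \sum_i\min(v_i^2,9\tau^2)\le\lambda^qk^{1-q/2}(3\tau)^{2-q}.
\]
Since $\|v\|\to\lambda$, normalization gives the stated rate. The exceptional
event contributes $O(N^{-2})$, which is smaller.

The steps need $N$, $|J|^2\le N$ and $N$ running sums, besides $J$ and $u$.
Keeping all numbers to $O(\log N)$ bits makes the rounding errors smaller than
$N^{-2}$, which does not affect the bounds above. \hfill$\Box$

\section{Proofs of the lemmas}\label{sec:lemmas}

\subsection{Proof of Lemma \ref{lem:h}}

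(a) Under $\gamma$, $\log\ell_g$ is $N(-v/2,v)$ with
$v=\mu^2\|g\|^2\le2\Lambda^{-6}$. So
$\gamma(h_g\ne\ell_g)\le2e^{-c\Lambda^2}$. Since $\gamma\ell_g^4\le C$, the first
claim follows from Cauchy--Schwarz. The derivative of $\ell_g$ in $g$ along a
unit vector $u$ has squared norm
$\mu^2e^v(1+\mu^2\langle g,u\rangle^2)\le C\mu^2$. Integrating along the segment
from $g$ to $g'$, and using $|h_g-h_{g'}|\le|\ell_g-\ell_{g'}|$, gives the
second.

(b) Let $d=\log(1/\gamma(\B))\le\zeta/8$. Then $D(\gamma^\circ\|\gamma)=d$ and
$D(\rho\|\gamma)=D(\rho\|\gamma^\circ)+d$. Coupling both laws with $\gamma$ by
(F2) gives the first claim. With (a), it yields
$\|h_\rho-h_{\gamma^\circ}\|_\gamma^2\le C\mu^2(D(\rho\|\gamma^\circ)+\zeta)$.
For independent $g,g'\sim\gamma^\circ$ we have $|\mu^2\langle g,g'\rangle|\le1$,
and by symmetry
\[
 \Big\|\int\ell_g\,\gamma^\circ(dg)-1\Big\|_\gamma^2
 =\E\cosh(\mu^2\langle g,g'\rangle)-1\le\mu^4\E\langle g,g'\rangle^2\le C\mu^4b .
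\]
By (a), replacing $\ell_g$ by $h_g$ changes the norm by at most $\zeta$.

(c) Write $g=\|g\|u$, and let $\nu^u$ be the law of $\langle u,x\rangle$ under
$\nu$. The function $h_g$ is a $2\mu\|g\|$-Lipschitz function of
$\langle u,x\rangle$. By (F2) in dimension one,
\[
 (\nu h_g-\gamma h_g)^2\le16\mu^2b\,D(\nu^u\|N(0,1)).
\]
Under $\gamma^\circ$ the direction $u$ is uniform. Applying (F1) in a uniformly
random orthonormal basis shows that the mean of $D(\nu^u\|N(0,1))$ is at most
$D(\nu\|\gamma)/b$. Finally $|\gamma h_g-1|\le\zeta$ by (a). \hfill$\Box$

\subsection{Proof of Lemma \ref{lem:pure}}

We remove the sets one at a time. Let $A'$ be the part of $A$ that remains, and
suppose that $Q_0(A')>\delta Q_0(A)$. A \textit{product density} is a function
$f=\prod_if_i(x_i)$ in which each $f_i$ is a probability density with respect to
$\gamma$. For such an $f$ and $v\in\R$, put
\[
 E(f,v)=A'\cap\{\log f\ge v\},\qquad \Phi(f,v)=v+2\log Q_0(E(f,v)).
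\]
Markov's inequality gives $Q_0(E(f,v))\le e^{-v}$, so
$\Phi(f,v)\le\log Q_0(E(f,v))\le0$. Choose $(f,v)$ with $\Phi(f,v)$ within $1$
of the supremum, and remove $E=E(f,v)$. Comparison with $f=1$, $v=0$ shows that
\[
 \log Q_0(E)\ge\Phi(f,v)\ge2\log Q_0(A')-1 .
\]
This is the required lower bound on $Q_0(E)$. It also shows that the procedure
ends after finitely many steps.

Let $\nu'\le e^t\nu$, and let $f'$ be the product of the marginal densities of
$\nu'$. For every $r$ we have $\Phi(f',v+r)\le\Phi(f,v)+1$. Therefore
\[
 \nu'(\log f'\ge v+r)\le e^t\,\frac{Q_0(E(f',v+r))}{Q_0(E)}\le e^{t+(1-r)/2}.
\]
Integrating this tail gives $\E_{\nu'}\log f'\le v+2t+3$. On the other hand,
$\log f\ge v$ on $E$. Hence
\[
 \sum_iD(\nu_i'\,\|\,f_i\gamma)=\E_{\nu'}\log\frac{f'}{f}\le2t+3 .
\]
The same bound holds for $\nu$ itself with $t=0$. Pinsker's inequality and the
triangle inequality now give $\sum_i\TV(\nu'_i,\nu_i)^2\le(2t+3)+3$.
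\hfill$\Box$

\subsection{Proof of Lemma \ref{lem:lln}}

We use (F3) repeatedly. The class $\{\log\ell_g:g\in\B\}$ has
\[
 \mathcal R\le\mu\sqrt{2b}\,\sqrt{b/N}+\mu^2b/\sqrt N\le C\sqrt{b/N}.
\]
Both $h_g$ and $(h_g-\ell_g)_+=(1-\Lambda^{-2}-\ell_g)_+$ are fixed
$2$-Lipschitz functions of $\log\ell_g$. So the class $\mathcal H$, the two
families in $\mathcal V$, and the classes $\{\log f:f\in\mathcal H\}$ and
$\{(\log f)^2:f\in\mathcal H\}$ all have $\mathcal R\le C\sqrt{b/N}$.

The classes $\{Y_F\}$ and $\{V_F\}$ are sums of $m$ such classes. Each of the
three families in $\mathcal U$ is obtained from one of them by an
$e^6$-Lipschitz map, and so has $\mathcal R\le Cm\sqrt{b/N}$.

It remains to pass to absolute deviations. In each family, the largest absolute
deviation is at most the sum of the two one-sided suprema plus the absolute
deviation of any one member. The last has expectation at most $Cm/\sqrt N$ for
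$\mathcal U$, whose members are bounded by $Cm$, and at most $C/\sqrt N$ for
$\mathcal V$. \hfill$\Box$

\subsection{Proof of Lemma \ref{lem:norm}}

Write $Y=Y_F$ and $V=V_F$, and note that $|\log F_j|\le2\Lambda^{-2}$. Let
$\omega$ be any product law on $(\R^b)^m$. Since $e^u\le1+u+u^2$ for $|u|\le1$,
\begin{equation}\label{eq:mgf}
 \omega e^{\Lambda^2Y/2}\le\exp\Big(\frac{\Lambda^2}2\,\omega Y
 +\frac{\Lambda^4}4\,\omega V\Big),\qquad
 \omega e^{\Lambda^4V/4}\le\exp\Big(\frac{\Lambda^4}2\,\omega V\Big).
\end{equation}
Call $\omega$ \textit{good} if $\omega Y\le2$ and $\omega V\le2\Lambda^{-2}$.
For a good $\omega$, \eqref{eq:mgf} gives
\begin{equation}\label{eq:trunc}
 0\le\omega e^Y-\omega e^{\min(Y,6)}
 \le e^{6-3\Lambda^2}\,\omega e^{\Lambda^2Y/2}\le\zeta .
\end{equation}

First take $\omega_0=\gamma^{\otimes m}$. Lemma \ref{lem:h}(a) gives
$|\gamma F_j-1|\le\zeta$, so $\omega_0Y\le m\zeta$ and
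$|\omega_0e^Y-1|\le2m\zeta$. Since $F$ is small,
$\omega_0V\le2\Lambda^{-5/2}$. Thus $\omega_0$ is good, and both expectations in
\eqref{eq:mgf} are at most $\exp(C\Lambda^{3/2})$. It follows that
\begin{equation}\label{eq:null}
 \omega_0(Y-1)_+\le\zeta,\qquad\omega_0(V-\Lambda^{-2})_+\le\zeta,\qquad
 |\omega_0e^{\min(Y,6)}-1|\le3m\zeta .
\end{equation}

Let $G(F)$ be the set of $i$ for which $\nu^{(i)}$ is good. By Jensen's
inequality, the fraction of indices outside it is at most
\[
 \avg\Big[\nu^{(i)}(Y-1)_++\Lambda^2\,\nu^{(i)}(V-\Lambda^{-2})_+\Big]
 \le(1+\Lambda^2)(\zeta+\bar\Delta_0)\le C\varepsilon ,
\]
where we used \eqref{eq:null} and \eqref{eq:regular}.

Since $\nu^{(i)}$ is a product law, $\psi_i(F)=\nu^{(i)}e^Y$. For $i\in G(F)$,
\eqref{eq:trunc} shows that this is within $\zeta$ of
$\nu^{(i)}e^{\min(Y,6)}\le e^6$. The average of the latter quantity over all $i$
is within $\bar\Delta_0+3m\zeta$ of $1$, by \eqref{eq:null}. The indices outside
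$G(F)$ contribute at most $C\varepsilon$ to that average. \hfill$\Box$

\end{document}
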